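# Beating Christofides in Nearly Linear Time

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a randomized (3/2 − δ)-approximation for metric TSP that runs in nearly linear time, for an absolute constant δ > 0. The metric may be the shortest-path metric of a sparse graph, and the guarantee holds against the Held–Karp bound. We also give a nearly linear time approximation scheme for the Chinese postman problem.

## 1. Introduction

Let G = (V,E) be a connected graph with n vertices, m edges and costs c ≥ 0. A *tour* is a cyclic order of V, priced by shortest-path distances. Write ∂S for the edges leaving S and E(S) for the edges inside S. The Held–Karp bound is

HK = min { c(x) : x ≥ 0, x(∂S) ≥ 2 for all ∅ ≠ S ⊊ V }.

It satisfies MST ≤ HK ≤ OPT. We count arithmetic operations at unit cost, and Õ hides polylogarithmic factors.

Chekuri and Quanrud [CQ17] compute a feasible x of cost at most (1+ε)HK in Õ(m/ε²) time, with high probability. They asked how quickly one can find a tour of Christofides' quality. To my knowledge, the best previous results are the first four rows below.

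| Ratio | Time | Source |
|---|---|---|
| 2 | Õ(m) | doubling a minimum spanning tree |
| 3/2 + ε | Õ(m/ε² + n^1.5/ε³) | [CQ18] |
| 3/2 | Õ(min{m^1.5, mn + n^2.5}) | Christofides and Serdyukov, using [GT91] |
| 3/2 − 10⁻³⁴ | polynomial | [KKO21, KKO22, GKL24] |
| **3/2 − δ** | **Õ(m)** | **this paper** |

Recent advances on general matching ([LLZ26], and the almost-linear algorithm of OpenAI reported there) concern maximum cardinality. Even an exact weighted matching algorithm would only give ratio 3/2 in Christofides' algorithm.

**Theorem 1.** There is an absolute constant δ > 0 and a randomized Õ(m)-time algorithm that, with high probability, returns a tour of cost at most (3/2 − δ)·HK.

An *O-join* is an edge set whose odd-degree vertices are exactly O.

**Theorem 2.** Given an even set O ⊆ V and ε ∈ (0,1), one can find an O-join of cost at most opt + ε·c(E) in expected time 2^{O(1/ε²)} m log⁴ m. In particular, the Chinese postman problem, whose optimum is c(E) plus the cost of a minimum join, has a (1+ε)-approximation in this time.

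The constant δ comes from a compactness argument. I do not claim that it matches 10⁻³⁴, and the algorithm is not practical.

The proof has three parts.

- Section 2 proves Theorem 2 by repeatedly replacing tube-like parts of the graph by paths.
- Section 3 computes, in nearly linear time, a constant-accuracy substitute for the maximum-entropy tree distribution. The algorithm of [KKO22] fits marginals to accuracy 2⁻ⁿ.
- Section 5 shows that the substitute still beats 3/2. It follows the charging scheme of [KKO21], which we must reprove under weaker hypotheses.

Section 4 combines these parts.

## 2. Joins in nearly linear time

Replace each edge e by a path of ⌊c_e/u⌋ + 1 unit edges, where u = εc(E)/m. The result has L ≤ 2m/ε edges. After rescaling by u, the cost of any original edge set has changed by at most εc(E). So it suffices to achieve additive error O(εL) in an unweighted multigraph with L edges.

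### 2.1 Basic operations

**Lemma 3.** In a graph with N edges, nonnegative costs and diameter at most R, a join within O(αNR) of optimal can be found in time O(Nα⁻¹ log α⁻¹ + N log N).

*Proof.* Discard loops and edges costing more than R. Split vertices into zero-cost paths so that all degrees are at most 3.

We use the standard reduction to matching. Replace each vertex v by a zero-cost clique with one node per incident edge. Add one more node if needed, so that the clique has odd size exactly when v ∈ O. Each original edge joins its two nodes. The resulting graph has N′ = O(N) nodes, and its perfect matchings project onto exactly the O-joins.

Give each edge weight 2R minus its cost. A matching M that misses u nodes has weight RN′ − Ru − c(M). The algorithm of [DP14] finds a (1−α)-approximate maximum-weight matching in time O(Nα⁻¹ log α⁻¹). It satisfies c(M) + Ru ≤ opt + αRN′.

The projection of M has the wrong parity at no more than u vertices. Correct these inside a shortest-path tree, at cost at most Ru. ∎

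A reduction has *loss* ℓ if a solution of the new instance with additive error a yields one of the old instance with error at most a + ℓ. We use two reductions.

**Contraction.** Contracting an edge set Z, and adding up parities, has loss |Z|. The optimum does not increase, and any join lifts using edges of Z.

**Replacing a piece.** A *piece* is a connected subgraph that meets the rest of the graph only in one or two *terminals*.

With one terminal, solve the piece and delete it, updating the terminal's parity.

With two terminals a and b, the edge sets having the correct parities at all non-terminals fall into two classes, according to the parity at a. Find a solution in each class. Taking the symmetric difference with a shortest a–b path of the piece switches classes. Hence we may assume that the two solutions J₀, J₁ satisfy

0 ≤ w := |J₁| − |J₀| ≤ dist_piece(a,b).

Commit to J₀, update the parities, and replace the piece by an a–b path of length w. If w = 0, identify a and b. Using the new path means switching to J₁.

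In both cases, if the piece is solved with additive error ℓ, the loss is ℓ.

Call a subgraph *s-dense* if every vertex is within distance s of it. Let Φ_s be the least number of edges in a connected s-dense subgraph.

**Neither reduction increases Φ_s.** Indeed, each gives a surjection on vertices that sends adjacent vertices to adjacent or equal ones. On a two-terminal piece, send v to position min(dist_piece(a,v), w) of the new path.

### 2.2 Most scales have few junctions

An *r-net* is a maximal set of *centers* at pairwise distance at least r. It can be found in expected time O(L log L) [EHS20].

Breadth-first search from the centers partitions the vertices into connected *cells* of radius less than r. A cell contains every vertex at distance less than r/2 from its center. Let Q be the simple adjacency graph of the cells. A *junction* is a cell of degree at least 3 in Q. Let b_r count the cells that are junctions or adjacent to one.

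The next lemma is in the spirit of Jones's traveling salesman theorem [Jon90].

**Lemma 4.** If r = 100s for a positive integer s, then r·b_r = O(Φ_s − Φ_r).

*Proof.* Put Δ = Φ_s − Φ_r, and let d denote graph distance.

*Pruning.* Take a tree attaining Φ_s and, s times, delete all its leaves. If at some point at most one edge remains, the graph has diameter at most 4s + 1 < r, so b_r = 0.

Otherwise let F be the resulting tree, with tree distance d_F. It is 2s-dense. The number of leaves never increases during pruning, so F has at most Δ/s leaves. Hence the set X₀ of vertices of F with degree other than 2 has size at most 2Δ/s.

*Shortcuts.* Call p ∈ F a *shortcut point* if d_F(p,X₀) > 10s and some p′ ∈ F has d(p,p′) ≤ 5s and d_F(p,p′) > 10s. Let X₁ be a maximal set of shortcut points at pairwise F-distance more than 20s. The F-balls I_p of radius 10s around the points p ∈ X₁ are disjoint paths of degree-2 vertices.

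Draw an arc from p to p″ ∈ X₁ when p′ ∈ I_{p″}. This digraph has no loops and has out-degree at most 1. It is therefore 3-colorable and has an independent set of size at least |X₁|/3.

Process the points p of that set in turn. Add a link pp′. The cycle it creates runs along one whole half of I_p. Delete the 10s edges and the interior vertices of that half. We again have a tree, and no endpoint of a link is ever deleted.

Finally replace the links by shortest paths. The result is connected and 12s-dense, and it has at least 5s|X₁|/3 fewer edges than F. Thus |X₁| ≤ Δ/s.

*Tubes.* Let X = X₀ ∪ X₁, and let πv be a vertex of F nearest to v. If d(v,w) ≤ s then d(πv,πw) ≤ 5s. By the maximality of X₁,

(∗) if d_F(πv,X) > 20s and d(v,w) ≤ s, then d_F(πv,πw) ≤ 10s.

Let v be a center with d_F(πv,X) > 50r. Iterating (∗) shows that every vertex within distance 4r of v projects to within F-distance 40r of πv. These projections lie on one path of F − X, and (∗) applies at all of them.

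Let z be v or the center of a neighboring cell, and suppose its cell has three neighbors. Two of their centers, z′ and z″, project to the same side of πz, say with πz′ between πz and πz″. There is a z–z″ path of length less than 2r inside the cells of z and z″. By (∗), it contains a vertex w with d_F(πw,πz′) ≤ 10s. Then d(w,z′) ≤ 14s < r/2, so w lies in the cell of z′. This is a contradiction.

So every center counted by b_r projects to within F-distance 50r of X. Projections of distinct centers are at least r − 4s apart. The set X cuts F into |X| − 1 paths, and each contains O(1) of these projections. Hence b_r = O(|X|) = O(Δ/s). ∎

### 2.3 Proof of Theorem 2

Put q = ⌈1/ε⌉, t = q², P = ⌈q log L⌉ and r_j = 100^{jt}. We run rounds j = 1, 2, … until one vertex remains. Round j turns the current graph G_j into G_{j+1} as follows.

1. Among the t powers r of 100 in (r_{j−1}, r_j], choose one minimizing r·b_r. Write b = b_r.

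2. Call the components of Q minus its junctions *corridors*. Each is a path or a cycle. The *weight* of a cell is the number of edges inside it. Number the cells of each corridor consecutively, and declare its lightest residue class modulo P (possibly empty) to be *gates*.

3. In each corridor adjacent to a junction, call the first q and last q cells *outer*. If the corridor has at least 2q cells, also make a gate of the lightest cell in each of these two groups.

4. Contract every gate. For each component Y of Q minus the gates that contains a junction, contract a subgraph connecting the centers of Y's cells and of the adjacent gates. Build this subgraph inside those cells, using fewer than 2r edges per cell.

5. Use the contracted vertices as terminals. If there are none, use an arbitrary vertex. The edges meeting a component of Q minus the gates form a piece. So do the edges between two adjacent gates. Replace every piece, using Lemma 3 with α = 100^{−2t}P^{−2}.

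A component containing a junction has one terminal, and all its vertices are within distance r of that terminal. Any other component has fewer than 2P cells and at most two terminals. So step 5 is valid, and every piece has diameter O(Pr).

The process ends at the latest when r > L. There are therefore O(log L) rounds.

*Loss from contraction.* The gates of step 2 cost at most L/P.

There are at most 2qb outer cells. Every cell or gate joined up by a connecting subgraph in step 4 is a junction or an outer cell. So these subgraphs cost O(qbr).

Let M be the total weight of the outer cells. The gates of step 3 cost at most M/q. The graph G_{j+1} has no more edges than the union of one shortest terminal-to-terminal path from each two-terminal piece. That union has fewer than 2r edges in any cell. Hence

M ≤ |E(G_j)| − |E(G_{j+1})| + 4qbr.

*Loss from solving pieces.* A *thread* is a path whose interior vertices have degree 2 and are not in O. We treat each thread as one weighted edge when applying Lemma 3.

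A round at scale r leaves at most one thread per gate, hence O(L/r) threads. The next round splits threads at most once per new terminal. So the pieces of any round have N weighted edges in total, with Nr = O(100^{2t}L). This also holds in round 1. The loss is O(α·N·Pr) = O(L/P).

*Total.* By Lemma 4 and step 1,

br = O(1/t)·(Φ_{r_{j−1}}(G_j) − Φ_{r_j}(G_j)).

Since Φ_{r_j}(G_{j+1}) ≤ Φ_{r_j}(G_j), these bounds telescope to O(L/t). The total loss is

O(L log L / P) + L/q + O(qL/t) = O(εL).

Each round takes expected time 2^{O(t)} L log³ L, and the reductions can be undone in linear time. ∎

## 3. Calibrated random trees

A *subtour solution* on a multigraph with vertex set W ∪ {v₀} is a vector x ≥ 0 with all degrees equal to 2 and all cuts at least 2. For nonempty S ⊆ W,

|S| − 1 − x(E(S)) = x(∂S)/2 − 1.  (1)

Thus x restricted to E(W) lies in the spanning tree polytope.

Split each edge at v₀ into two halves. This gives two edge sets, each of mass 1. A *1-tree* is a spanning tree of W together with one edge from each set. In a *weighted 1-tree distribution*, the spanning tree has probability proportional to the product of positive weights λ_e of its edges. The two edges at v₀ are chosen independently with probabilities x_e.

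**Definition.** A weighted 1-tree distribution with marginals x̃ is *ε-calibrated* to x if

- |x̃_e − x_e| ≤ εx_e for every edge e, and
- |x̃(E(S)) − x(E(S))| ≤ ε(x(∂S)/2 − 1) for every nonempty S ⊆ W.

**Theorem 5.** There are absolute constants ε₀, δ₀ > 0 with the following property. Let T be drawn from a distribution that is ε₀-calibrated to a subtour solution x. For any costs c ≥ 0, the cheapest join in the support of x on the odd-degree vertices of T has expected cost at most (1/2 − δ₀)c(x).

We prove this in Section 5. Here we construct calibrated distributions.

Minimizing the maximum-entropy dual to moderate accuracy controls the constraints only on average. To control all of them, we restart with a slowly growing ℓ₁ penalty. The idea is related to Ekeland's variational principle and to recursive regularization [All18].

**Lemma 6.** Let 𝒯 be a finite set and ψ: 𝒯 → [−1,1]^d, with 0 in the convex hull of ψ(𝒯). Let ν_θ(T) ∝ exp⟨θ,ψ(T)⟩. For α, ξ ∈ (0,1), with probability 1 − ξ one can find θ with ‖E_{ν_θ}ψ‖_∞ ≤ α. The algorithm uses poly(1/α, log(d/ξ), log log|𝒯|) samples from distributions ν_{θ′}, and O(d) further time per sample.

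*Proof.* Let F(θ) = log Σ_T exp⟨θ,ψ(T)⟩. Then F is convex and nonnegative, ∇F = E_{ν_θ}ψ, and each ∂²F/∂θ_i² is at most 1. Define

gap_a(θ) = sup_{θ′} [ F(θ) − F(θ′) − a‖θ′ − θ‖₁ ].

We have gap₀(0) ≤ g₀ := 1 + log|𝒯|. Set J = ⌈log₂(8g₀/α²)⌉ and σ = α/(2J).

Suppose gap_a(θ) ≤ g and a + σ ≤ 1. We find θ⁺ with gap_{a+σ}(θ⁺) ≤ g/2. Let

h(θ′) = F(θ′) + (a+σ)‖θ′ − θ‖₁.

Then h(θ′) ≥ h(θ) − g + σ‖θ′ − θ‖₁. So h has a global minimizer in the ℓ₁-ball of radius D = g/σ about θ.

The subgradients of h have ℓ_∞-norm at most 2. By Hoeffding's inequality, sampling estimates them to ℓ_∞-error σ/8. With such estimates, K steps of entropic mirror descent on the ball reach error O(D√(log(2d)/K)) + σD/4. So O(σ⁻² log 2d) steps give θ⁺ with h(θ⁺) ≤ min h + g/2. By the triangle inequality, every θ′ satisfies

F(θ⁺) ≤ F(θ′) + (a+σ)‖θ′ − θ⁺‖₁ + g/2,

as required.

After J stages, gap_{α/2}(θ) ≤ α²/8. Suppose some partial derivative has absolute value α/2 + u with u > 0. Moving that coordinate downhill by u shows gap_{α/2}(θ) ≥ u²/2. Hence u ≤ α/2. ∎

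We use two known algorithms.

- **Sampling** [ALOVV21]. For arbitrary positive weights, a weighted spanning tree can be sampled to total variation error ξ in time O(m log m log(m/ξ)).
- **Congestion approximators** [RST14, Pen16]. For polynomially bounded capacities z, one can compute with high probability, in Õ(m) time, a laminar family ℛ with the following property. If b is a vector on the vertices with sum zero, and |b(R)| ≤ z(∂R) for all R ∈ ℛ, then |b(S)| ≤ Γ·z(∂S) for all S. Here Γ = log^{O(1)} n.

A *priced multigraph* has one or more copies of each vertex of G, and each of its edges has a cost at least the G-distance between its ends. Any connected spanning Eulerian multiset of its edges can be shortcut to a tour of no greater cost.

**Proposition 7.** Let M be a loopless 2k-edge-connected priced multigraph on V, with k ≥ 2 and n ≥ 3. In time Õ(|E(M)|)·poly(k/ε), with high probability, we can construct:

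- a priced multigraph with O(|E(M)|) edges;
- a subtour solution z on it, with every z_e ≥ 1/(2k) and c(z) ≤ (c(M) + 5HK)/k;
- weights whose 1-tree distribution is ε-calibrated to z.

*Proof.* *Making the degrees 2.* Let C be the Hamiltonian cycle given by a preorder of a minimum spanning tree, priced by tree distances. Then c(C) ≤ 2HK.

In M + C, replace each vertex by a zero-cost cycle with one copy for each incident edge. Put z′ = 1/k on the edges of M + C, and z′ = 1 − 1/(2k) on the new cycles. All degrees are 2. Every cut has value at least 2:

- If it splits no cycle, this follows from the connectivity of M.
- If it splits at least two cycles, its value is at least 4 − 2/k.
- If it splits exactly one, that cycle contributes at least 2 − 1/k. The cut also contains an edge of M + C, because M + C has no cut vertex.

*Moving into the interior.* List the N copies cyclically in the order of C. Let z″ put 1/2 on each pair at cyclic distance 1 or 2, again priced by tree distances. Then c(z″) ≤ 3HK, and all degrees are 2. In the square of a cycle on N ≥ 5 vertices, every cut with at least two vertices on each side has at least six edges.

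Set z = (1 − 1/k)z′ + z″/k. For 2 ≤ |S| ≤ N − 2 we get z(∂S) ≥ 2 + 1/k, and hence

z(∂S)/2 − 1 ≥ z(∂S)/(6k).  (2)

*Calibration.* Choose v₀. Compute ℛ for z, and complement its sets that contain v₀. For spanning trees T of W, use the features

(1[e ∈ T] − z_e)/z_e for e ∈ E(W), and (|T ∩ E(R)| − z(E(R)))/z(∂R) for R ∈ ℛ.

The forest T[R] has at most |∂R| ≤ 2k·z(∂R) components, so all features lie in [−2k,2k]. By (1), some distribution gives them all mean zero.

The features are affine in T, so each ν_θ is a weighted spanning tree distribution. Its weights, and the features of a sample, can be computed in nearly linear time using lowest common ancestors in ℛ. Lemma 6, applied after rescaling, makes every feature mean at most α = ε/(12kΓ) in absolute value. This gives the first calibration condition.

Let h be the resulting marginal vector minus z; it vanishes on the edges at v₀. Put b(v) = h(∂v). Then b sums to zero, and

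b(S) = 2h(E(S)) + h(∂S).

So |b(R)| ≤ 3α·z(∂R) for R ∈ ℛ. It follows that |h(E(S))| ≤ 2αΓ·z(∂S) for every S. With (2), this is the second calibration condition. For singletons and for S = W, both sides of that condition are zero. ∎

## 4. Proof of Theorem 1

The error in Theorem 2 is proportional to the total cost of the graph. We therefore first reduce to an LP solution whose support costs O(HK). Fix a sufficiently small constant ε ≤ ε₀. Instances of bounded size are solved exactly, which suffices by [KKO22].

**Step 1.** Compute x with c(x) ≤ (1+ε)HK by [CQ17], and cap its entries at 2. Let k₁ = Θ(ε⁻² log n). Round each (1+ε)k₁x_e to an adjacent integer, independently and without bias.

By Karger's sampling theorem [Kar99], independent sampling preserves all cuts to within 1 ± ε/2 with high probability when the minimum expected cut is Ω(ε⁻² log n). So the resulting multigraph is 2k₁-edge-connected with high probability. Proposition 7 gives z₁, of expected cost at most (1+O(ε))HK, and a calibrated distribution.

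**Step 2.** This step uses the rounding idea of [KKOZ22]. Draw k = ⌈ε⁻³⌉ independent 1-trees T₁, …, T_k. Double a bridge of T_i if its cut contains fewer than 2(1−3ε)k edges of the other 1-trees. These counts take nearly linear time, using lowest common ancestors.

The union is 2k₂-edge-connected, where k₂ = ⌊(1−3ε)k⌋. Indeed, if a cut originally had fewer than 2(1−3ε)k edges, every T_i now contributes at least two edges to it.

Given T_i, the count for one of its bridges has mean at least 2(1−2ε)k. By negative correlation, its variance is at most its mean. Chebyshev's inequality shows that the bridge is doubled with probability O(1/(ε²k)) = O(ε). So the union has expected cost at most (1+O(ε))k·c(z₁).

Identify the copies of each vertex, delete loops, and apply Proposition 7 again. We obtain z₂, of expected cost at most (1+O(ε))HK. Its support has Õ(m) edges and total cost at most 2k₂·c(z₂).

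**Step 3.** Draw a 1-tree T calibrated to z₂. Apply Theorem 2, with parameter ε/k₂, to the support of z₂ and the odd-degree vertices of T. Add the join to T and shortcut.

By Theorem 5, the expected cost is at most (3/2 − δ₀ + O(ε))HK. Keep the doubled-tree tour, of cost at most 2HK, as a fallback, and stop any run that exceeds its time budget. Failures, timeouts and sampling errors can be given total probability at most ε, so they add only O(ε)HK.

For small ε the expectation is at most (3/2 − δ₀/2)HK. By Markov's inequality, the cheapest of O(log n) independent runs, compared before shortcutting, costs at most (3/2 − δ₀/4)HK with high probability. ∎

## 5. Proof of Theorem 5

Write F_T = |F ∩ T|. Call a set S ⊆ W *connected* if T[S] is connected, and *odd* if (∂S)_T is odd. By [EJ73], the cheapest join costs at most c(y) for any y ≥ 0 with y(∂S) ≥ 1 for all odd S. We construct such a y by perturbing x/2.

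The reduction events and payments below are modeled on [KKO21]. We replace its quantitative probability estimates by limit arguments, which need only approximate marginals.

Fix ω = 10⁻⁴ and τ = 0.57. We choose positive constants p₀, p₁, ζ, p, η in this order, each sufficiently small in terms of the earlier ones. We set ε₀ = η. Constants hidden by O(·) do not depend on these choices. We may split edges into parallel copies, dividing x and λ proportionally.

### 5.1 The cut hierarchy

An *η-hierarchy* is a laminar family of *nodes* S ⊆ W that contains W and all singletons, with x(∂S) ≤ 2 + η for every node. Each non-singleton node is of one of two kinds.

- A *degree node* has at least three children.
- A *path node* S has ordered children u₁, …, u_ℓ, with ℓ ≥ 2 and x(E(u_i,u_{i+1})) ≥ 1 − η. The sets A = ∂S ∩ ∂u₁ and B = ∂S ∩ ∂u_ℓ each have mass at least 1 − η. The remainder C of ∂S has mass at most η.

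A path node is *left-happy* if A_T is odd and C_T = 0. It is *right-happy* if B_T is odd and C_T = 0.

We cite the following reduction from all near-minimum cuts to a hierarchy. It combines Theorem 5.2 of [KKO22], on cuts crossed on both sides, with the treatment of cuts crossed on one side and the hierarchy construction in that paper's appendices. These results hold for an arbitrary distribution with marginals x.

**Theorem 8** [KKO22]. Let η₀ > 0 be sufficiently small, and let μ be any distribution of 1-trees with marginals x. There are an O(η₀)-hierarchy and a vector s* = s*(T) ≥ 0, with E_μ s*_e = O(η₀)x_e, such that every odd U ⊆ W with x(∂U) < 2 + η₀ satisfies one of the following.

- **(a)** s*(∂U) ≥ 1.
- **(b)** U is a child of a degree node.
- **(c)** U is the union of a proper prefix of the children of a path node that is not left-happy, or of a proper suffix of one that is not right-happy.

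Let ν be our calibrated distribution. By (1) and calibration, (x − (1−η)x̃)/η is a convex combination of 1-trees. So some μ with marginals exactly x satisfies μ ≥ (1−η)ν.

Apply Theorem 8 to this μ, with η₀ = Θ(η) chosen to give an η-hierarchy. Then E_ν s*_e = O(η)x_e. All probabilities from now on refer to ν.

By (1) and calibration, every node is connected with probability at least 1 − η. For a child u of S, put ∂↑u = ∂u ∩ ∂S and ∂→u = ∂u ∖ ∂S. Since x(∂(S∖u)) ≥ 2,

x(∂→u) ≥ 1 − η and x(∂↑u) ≤ 1 + η.

For each node u, fix a *split* of ∂u into two sides, each of mass within 2ζ of 1:

- For a path node, use A and B ∪ C.
- Otherwise, if some child w of u has x(∂↑w) ≥ 1 − ζ, use one such ∂↑w as a side.
- Otherwise choose any split.

### 5.2 Probabilistic tools

Weighted 1-tree distributions are strongly Rayleigh [BBL09]. We use these standard facts.

- **(T1)** Each F_T is a sum of independent Bernoulli variables. Distinct edges are nonpositively correlated.
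- **(T2)** Given that S is connected, T[S] is a weighted spanning tree of S. It is independent of T ∖ E(S), which is a weighted 1-tree of the graph with S contracted.
- **(T3)** For f ∈ E(W), the laws given f ∉ T and given f ∈ T can be coupled to differ by one edge exchange [FM92].
- **(T4)** Let Z₁, …, Z_j count disjoint edge sets, let κ be a vector of nonnegative integers, and write Z_I and κ_I for sums over I. If Pr[Z_I ≥ κ_I] ≥ a and Pr[Z_I ≤ κ_I] ≥ a for all I, where a > 0, then Pr[Z = κ] has a positive lower bound depending only on a and κ. This is [KKO21, Proposition 5.1] together with log-concavity of the total count.

**Limits.** Consider a sequence of instances, each with a fixed number of named edge sets of bounded mass. Pass to a subsequence along which the joint law of the counts of all their Boolean combinations converges. By (T1), moments converge too. Call a set *rigid* if its limiting count is constant. In the limit:

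- **(L1)** Pr[Z = κ] > 0, provided that for each I either |κ_I − EZ_I| < 1, or |κ_I − EZ_I| = 1 and Z_I is not constant.
- **(L2)** The count of a subset of a rigid set D is uncorrelated with the count of any set disjoint from D. If D and D′ are rigid, so are D ∩ D′ and D ∖ D′.

Here (L1) follows from (T4). For (L2), nonpositive covariances that sum to zero must all vanish. In particular, Var (D∩D′)_T = −Cov((D∩D′)_T, (D′∖D)_T) = 0.

**Parity.** A Bernoulli sum Z with parameters t_i and mean μ has E(−1)^Z = ∏(1 − 2t_i). Distinguishing whether some t_i exceeds 1/2 gives:

- **(P1)** If μ = 1 + O(ζ), then Pr[Z even] ≤ (1 + e⁻²)/2 + O(ζ). Note that (1 + e⁻²)/2 < 0.5677.
- **(P2)** If μ < 1, then |E(−1)^Z| ≤ max(e^{−2μ}, 2μ − 1).

### 5.3 Good events

A *bundle* is the set e = E(u,v) of edges between two children of a degree node. Let Ev(e) be the event that u and v are connected and (∂u)_T = (∂v)_T = 2. Call e *good* if Pr[Ev(e)] ≥ p₀, and *bad* otherwise.

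Let St(e,u) be the event that Ev(e) holds and T has one edge in each side of u's split. A good bundle is *strong at u* if Pr[St(e,u)] ≥ p₁, and *weak at u* otherwise.

**Lemma 9.** For suitable p₀ and p₁, and all sufficiently small η ≤ ζ, the following hold.

1. At most one bundle at u is bad. If e is bad, then |x(e) − 1/2| ≤ ω and x(∂↑u) ≤ 1/2 + ω.
2. A bundle that is weak at u has mass within ω of 1/2 on one side of u's split, and mass at most ω on the other.
3. Two bundles e, f that are weak at u have their main mass on opposite sides, and Pr[Ev(e) ∩ Ev(f)] ≥ p₁.

*Proof.* We take limits of counterexamples. In a limit, the nodes involved are almost surely connected. Thus a bundle's count is 0 or 1, and means equal limiting masses.

*An exchange claim.* Let e = E(u,v) and f = E(u,w) be distinct bundles of limiting mass 1/2. Then there cannot be rigid sets D and D′ such that, up to sets of mass zero,

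f ⊆ D ⊆ f ∪ (∂v∖e) and e ⊆ D′ ⊆ e ∪ (∂w∖f).  (3)

To see this, condition on u, v, w being connected, contract them, and merge each of e and f into a single edge. Apply (T3) to f. Because D is rigid, the edge removed when f is added lies in ∂v with probability tending to 1. So when f is absent, the tree path from u to w almost surely passes through v.

Symmetrically, when e is absent, the tree path from u to v almost surely passes through w. These two path properties are incompatible. But e and f are uncorrelated by (L2), so both are absent with probability 1/4. This proves the claim.

Below, write X = ∂u∖e and Y = ∂v∖e, and let a be the limiting mass of e.

*Part 1.* Let p₀ and η tend to 0, with e bad. Then Ev(e) has limiting probability zero. Apply (L1) to the counts of (e,X,Y).

If a < 1/2, the value (0,2,2) has positive probability. If a > 1/2, or if a = 1/2 and X ∪ Y is not rigid, the value (1,1,1) has positive probability. Both values imply Ev(e). So a = 1/2 and X ∪ Y = ∂(u∪v) is rigid.

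By (L2), the count of ∂→u∖e is uncorrelated with e_T. That count is at least 1 when e_T = 0, because the parent is connected. So its mean is at least 1, which gives x(∂↑u) ≤ 1/2.

If f = E(u,w) were also bad, the two differences of the rigid sets ∂(u∪v) and ∂(u∪w) would satisfy (3). This proves Part 1 and fixes p₀.

*Part 2.* Now let p₁, ζ and η tend to 0, with e weak at u. In the limit, Ev(e) has positive probability and St(e,u) has probability zero. Denote the sides of u's split by A and B, and let a₁ and a₂ be the masses of e in them.

If a < 1/2, then (L1) gives positive probability to

(e, A∖e, B∖e, Y) = (0,1,1,2),

whose deviations from the mean are (−a, a₁, a₂, a). This value implies St(e,u), so a ≥ 1/2.

If a = 1/2, then X ∪ Y is not rigid: its mean is 3, while its count is even on Ev(e). So in every case (e,X,Y) = (1,1,1) has positive probability.

Given that u and v are connected and e_T = 1, the choice of edge within e is proportional to λ and independent of the rest of T. If a₁ and a₂ were both positive, this edge would lie on the side opposite the X-edge with positive probability. That again gives St(e,u). So we may assume a₂ = 0.

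Now (e, A∖e, B∖e, Y) = (1,0,1,1) implies St(e,u). Its deviations are (1−a, a−1, 0, a−1). By (L1), it can have probability zero only if

a = 1/2 and (A∖e) ∪ Y is rigid, with count 2.  (4)

This proves Part 2.

*Part 3.* Let f = E(u,w) also be weak at u. If both bundles lie in A, then A∖e = f and A∖f = e up to mass zero. So (4), applied to e and to f, gives the impossible situation (3).

Suppose then that e lies in A and f lies in B. The set A is not rigid, since otherwise (4) and (L2) would make A∖e rigid with mean 1/2. Likewise B is not rigid. By (L1), the value (e, A∖e, f, B∖f) = (1,1,0,0) has positive probability. By (4) for e and for f, each of u, v, w then has exactly two boundary edges. ∎

To *thin* an event to probability p means to intersect it with an independent coin flip. This preserves the conditional law of T.

For each good bundle e and each of its ends u, define an event R(e,u) of probability p:

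- If e is strong at u, thin St(e,u).
- If e and another bundle f are weak at u, thin Ev(e) ∩ Ev(f), and use the same event for both.
- Otherwise thin Ev(e).

**Lemma 10.** Each path node S has an event R(S) of probability p with these properties.

1. On R(S), the node S is connected, A_T = B_T = 1 and C_T = 0.
2. Given R(S), the tree T[S] has its law given that S is connected, and is independent of T ∩ ∂S.
3. For every node u ⊊ S and F ⊆ ∂u, the count F_T given R(S) is a Bernoulli sum of mean x(F) + O(ζ).

*Proof.* Let Ω be the event described in Part 1. For g ∈ A and h ∈ B, put w(g,h) = Pr[Ω and g,h ∈ T].

Suppose A′ ⊆ A and B′ ⊆ B satisfy x(A′) + x(B′) ≥ 1 + ζ. Apply (L1), with ζ fixed and η → 0, to (A′, A∖A′, B′, B∖B′) = (1,0,1,0). It shows that w(A′×B′) ≥ p₂ for some p₂ = p₂(ζ) > 0.

Form a network with arcs source → g → h → sink, of capacities p₂x_g, w(g,h) and p₂x_h. By the preceding bound, every cut has capacity at least p₂(1 − 2ζ). Take a maximum flow φ. Accept an outcome of Ω containing g and h with probability φ(g,h)/w(g,h). Thin the accepted event to probability p = min(p₁, p₂/2).

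Part 1 is immediate, and Part 2 follows from (T2).

The conditional marginals on A and B are at most x_g/(1 − 2ζ), and they sum to 1 on each set. So they differ from x by O(ζ) in total. A set F as in Part 3 meets at most one of A and B, so (F ∩ ∂S)_T is a single Bernoulli variable. The remaining count is an independent Bernoulli sum. Conditioning on S being connected changes its mean by O(√η), by Cauchy–Schwarz. ∎

Let u ⊊ S be a node. Apply (P1) to (∂u)_T − 1 and, if u is a path node, to its own sets A and B. This gives:

Given R(S), each of the events "u is odd", "u is not left-happy" and "u is not right-happy" has probability at most 0.568 < 0.997τ.  (5)

### 5.4 Reductions and payments

A *path edge* joins two children of a path node. Call an edge *active* if it is a path edge or lies in a good bundle. Define random reductions:

- r_g = x_g·1[R(S)] if g joins children of the path node S;
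- r_g = (τ/2)x_g·(1[R(e,u)] + 1[R(e,v)]) if g lies in the good bundle e = E(u,v);
- r_g = 0 otherwise.

Their means are px_g, τpx_g and 0, respectively. We now add payments that compensate for these reductions on cuts of types (b) and (c).

#### Path nodes

For a path node S, let

I_S = max{ 1[S not left-happy]·r(A∪C), 1[S not right-happy]·r(B∪C) }.

Each edge g between children of S receives the payment x_g I_S/(1−η).

**Lemma 11.** E I_S ≤ 0.998p.

*Proof.* The expression I_S is subadditive in r, so we may bound contributions separately. The edges of C contribute at most ηp. Every edge g ∈ A ∪ B contributes at most τpx_g, using (5) for path edges. Call this the *basic bound*. If S = W then I_S = 0. Otherwise there are three cases.

*The parent is a degree node.* We measure savings over the basic bound in units of τp.

- A bad bundle e at S saves x(e).
- A strong bundle saves (1 − O(ζ))x(e)/2. Indeed, given R(e,S), the node S is happy on both sides except with probability O(η/p₁).
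- Two weak bundles save at least 1/4 − ω − O(ζ) together. They lie mainly on opposite sides and share an event, so we pay a maximum instead of a sum.

If at most one bundle is weak, the others have total mass at least 1/2 − 2ω − η. So the saving is always at least 1/4 − ω − O(ζ). Therefore

E I_S ≤ (7/4 + ω + O(ζ))τp ≤ 0.998p.

*S is an interior child of a path node Ŝ.* Here x(∂↑S) ≤ η. Given R(Ŝ), with probability 1 − O(ζ) the tree has exactly one edge from S to each neighboring child, no other edge in ∂S, and no edge in C. In that case S is left-happy exactly when it is right-happy. By (5), E I_S ≤ (0.568 + O(ζ))p.

*S is an end child of a path node Ŝ.* Both ∂→S and ∂↑S have mass 1 + O(η). Given R(Ŝ), they are independent, and each contains exactly one tree edge with probability 1 − O(ζ).

Put a = x(A ∩ ∂→S). Up to O(ζ), the two edges lie in A with probabilities a and 1 − a. So S fails to be happy on both sides with probability at most 2a(1−a) + O(ζ). The set ∂→S therefore contributes at most

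(max(a,1−a)·2a(1−a) + O(ζ))p ≤ (8/27 + O(ζ))p.

The basic bound for ∂↑S is (τ + O(ζ))p. The total is below 0.9p. ∎

#### Degree nodes

For a child u of a degree node, put

I_u = 1[u odd]·r(∂↑u), d_u = E I_u/(τp), a_u = x(∂↑u).

Let σ = ζ²/10.

**Lemma 12.** We have d_u ≤ a_u. If 0.4 ≤ a_u ≤ 0.55, then d_u ≤ 0.997a_u. If a_u ≥ 0.4, then d_u ≤ a_u − 2σ.

*Proof.* An edge g contributes at most x_g to d_u. A path edge contributes at most 0.997x_g, by (5). This proves the first claim.

For a strict ancestor S of u, let D_S = ∂u ∩ ∂S. Consider a reduction event R of a bundle meeting D_S. Given R, the node S is connected except with probability at most η/p₁.

Given that S is connected, R depends only on edges outside E(S) and on independent coins. By (T2), the count (∂u∖D_S)_T is then independent of R and of (D_S)_T jointly. It equals 1 plus a Bernoulli sum of mean 1 − x(D_S) + O(√η). Hence (P2) gives

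- Pr[u odd | R] ≤ 3/4 if x(D_S) ∈ [0.4, 0.55];
- Pr[u odd | R] ≤ 1 − ζ/5 if x(D_S) ∈ [ζ, 1−ζ].

The first bound, applied to the parent of u, proves the second claim. The second bound proves the third claim whenever some strict ancestor has x(D_S) ∈ [ζ, 1−ζ].

Otherwise, let S be the highest strict ancestor with x(D_S) > 1 − ζ, and write D = D_S. If S = W, the edges of D are never reduced, and we are done. If S ≠ W, then D ∩ ∂→S has mass at least 1 − 2ζ. If the parent of S is a path node, these are path edges, and they save at least 0.003(1 − 2ζ) ≥ 2σ.

Suppose finally that the parent of S is a degree node. By the choice of splits, D lies in one side H of the split of S, and x(H∖D) = O(ζ). The count (∂u∖D)_T has mean at most 1 + O(ζ), and it is at least 1 when S is connected. So, outside an event of probability O(ζ), H_T = 1 implies (∂u)_T = 2.

For a bundle e that is strong at S, it follows that

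Pr[u odd | R(e,S)] ≤ O(ζ)/p₁ ≤ 1/2.

By Lemma 9, weak bundles contain mass at most 1/2 + 2ω of H. So mass at least 0.4 of D lies in strong or bad bundles. Each such edge g contributes at most 3x_g/4. The saving is at least 0.1 ≥ 2σ. ∎

**Lemma 13.** Let Q be a nonempty set of children of a degree node S. The good bundles meeting Q have total mass at least Σ_{u∈Q} d_u + σ.

*Proof.* Suppose first that Q omits some child. Let S′ be the union of the omitted children. The bundles meeting Q have total mass

½ ( Σ_{u∈Q} x(∂u) + x(∂S′) − x(∂S) ) ≥ |Q| − η.

By Lemma 12, every child has d_u ≤ 1 − σ − η. By Lemmas 9 and 12, a child with a bad bundle e has d_u + x(e) ≤ 1.997(1/2 + ω) ≤ 1 − σ − η. Summing over Q proves this case.

Now let Q consist of all k ≥ 3 children. The bundles have total mass at least k − 1 − η, the bad ones form a matching, and Σ d_u ≤ Σ a_u ≤ 2 + η.

- Suppose k = 3, with children u, v, w. If E(u,v) were bad, then a_u, a_v ≤ 1/2 + ω and a_w ≥ 1 − 2ω. The identity 2x(E(u,v)) = x(∂→u) + x(∂→v) − x(∂→w) would then give x(E(u,v)) > 0.99, contradicting Lemma 9. So all bundles are good. Some a_u is at least 2/3, so Σ d_u ≤ 2 + η − 2σ, which suffices.
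- Suppose k = 4 and two bundles are bad. Every a_u is then within 3ω of 1/2. So Σ d_u ≤ 0.997(2 + η), while the good mass is at least 2 − 2ω − η.
- In all other cases the good mass is at least 2.4. ∎

Since Σ d_u ≤ 3, Lemma 13 and the fractional Hall theorem give weights m(u,e) ≥ 0, supported on the good bundles at u, such that

Σ_e m(u,e) = 1 and Σ_u m(u,e)d_u ≤ (1 − σ/4)x(e).

An edge g in a good bundle e receives the payment (x_g/x(e))·Σ_u m(u,e)I_u.

### 5.5 The fractional join

Let s be the vector of payments minus reductions. Then s ≥ −x, and s vanishes on inactive edges. Put κ = pσ/50. Lemma 11 and the choice of the weights m give

E s_g ≤ −5κx_g for every active edge g.

Next, s(∂U) ≥ 0 for every odd U of type (b) or (c).

- In type (b), no bundle at U is reduced, because U is odd. These bundles receive at least I_U = r(∂↑U).
- In type (c), say U is a prefix of the path node S. The event R(S) fails, so the reductions on ∂U total at most r(A∪C) ≤ I_S. The cut contains all edges between two consecutive children, and these receive at least I_S.

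In both cases ∂U contains active mass at least 0.49. Define

s′_g = s_g − κx_g + 5κx_g·1[g active].

Then s′ ≥ −2x and E s′ ≤ −κx. We still have s′(∂U) ≥ 0 on these cuts, since 5·0.49 > 2 + η₀.

Finally, let β = η₀/10 and

y = x/2 + β(s′ + 6s*).

We have y ≥ (1/2 − 2β)x ≥ 0. Every odd set U satisfies y(∂U) ≥ 1:

- If x(∂U) ≥ 2 + η₀, then y(∂U) ≥ (1/2 − 2β)(2 + η₀) ≥ 1.
- In type (a), s′(∂U) ≥ −6 and 6s*(∂U) ≥ 6.
- In types (b) and (c), s′(∂U) ≥ 0.

Moreover, E y ≤ (1/2 − β(κ − O(η)))x. The constant κ was fixed before η. Taking η small enough proves Theorem 5 with δ₀ = βκ/2. ∎
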